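\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[a4paper,margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\DeclareMathOperator{\tw}{tw}
\newcommand{\T}{\mathcal{T}}
\newcommand{\C}{\mathcal{C}}
\newcounter{claim}
\newcommand{\sta}[1]{\par\medskip\refstepcounter{claim}\noindent(\theclaim) \emph{#1}\par\medskip}

\title[A grid theorem for theta-free graphs]{Layered wheels, even-hole-free graphs and a grid theorem for theta-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Sintiari and Trotignon constructed \emph{layered wheels} to show that even-hole-free graphs can have large treewidth and small clique number. We prove the converse: every even-hole-free graph of large treewidth has an induced subgraph which is a large complete graph or a layered wheel with many layers. Here a layered wheel consists of disjoint induced paths, drawn one below another, such that every vertex has a neighbor in every lower path, no edge passes a vertex of the path containing its upper end, and the neighbors above any vertex form a clique.

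More generally, we prove an induced-subgraph analog of the Grid Theorem for all theta-free graphs. The obstructions to bounded treewidth are complete graphs, line graphs of subdivided walls, and layered wheels. When the first two are excluded, the treewidth is within a constant factor of the largest number of layers in an induced layered wheel.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
\setcounter{subsection}{-1}

\subsection{The result in brief}
We determine which induced subgraphs are responsible for large treewidth in even-hole-free graphs:

\begin{theorem}\label{thm:ehf}
For every $k\geq 1$, every even-hole-free graph of sufficiently large treewidth has an induced subgraph which is a $k$-layered wheel.
\end{theorem}

Layered wheels are defined in Subsection~\ref{sub:def}; complete graphs are a degenerate case. Our main result, Theorem~\ref{thm:main}, extends Theorem~\ref{thm:ehf} to all theta-free graphs, with a bound that is linear in $k$.

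\subsection{Background}
All graphs are finite and simple. We say that $G$ \emph{contains} $H$ if some induced subgraph of $G$ is isomorphic to $H$, and that $G$ is \emph{$H$-free} otherwise. We write $\tw(G)$ for the treewidth of $G$ and $W_{t\times t}$ for the $t$-by-$t$ wall. A \emph{hole} is an induced cycle of length at least four, and a \emph{theta} is a subdivision of $K_{2,3}$. Every theta contains an even hole.

By the Grid Theorem of Robertson and Seymour \cite{GMV}, a graph has large treewidth exactly when it has a large subdivided wall as a subgraph. An analog for induced subgraphs must list the four \emph{basic obstructions}: complete graphs, complete bipartite graphs, subdivided walls, and line graphs of subdivided walls. Korhonen \cite{korhonen} proved that no others are needed when the maximum degree is bounded.

Even-hole-free graphs are a natural test case for the general problem, because the only large basic obstructions among them are complete graphs. In the wider class of theta-free graphs, line graphs of subdivided walls appear as well. In both classes the basic obstructions are not enough:

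\begin{theorem}[Sintiari and Trotignon \cite{ST}]\label{thm:ST}
There are (theta, triangle)-free graphs, and also (even-hole, $K_4$)-free graphs, of arbitrarily large treewidth.
\end{theorem}

These graphs are the original layered wheels. Variants of them have since refuted several conjectures \cite{ABBT,simple,CT}, and obstructions of this kind are regarded as the remaining difficulty in finding a grid theorem for induced subgraphs \cite{tw19}. To our knowledge, layered wheels have so far appeared only as constructions, and no theorem finds one inside a given graph. This leaves the following question.

\begin{question}\label{q:main}
Are layered wheels the only non-basic obstructions to bounded treewidth in even-hole-free graphs, or more generally in theta-free graphs?
\end{question}

\subsection{What is a layered wheel?}\label{sub:def}
The constructions in \cite{ST} involve many choices, such as the lengths and parities of certain paths. Question~\ref{q:main} calls for a definition that leaves these choices open. For $k\geq1$, a \emph{$k$-layered wheel} is a graph whose vertex set admits a partition into non-empty \emph{layers} $L_1,\ldots,L_k$ and a linear order $<$ with the following properties.
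\begin{enumerate}[(L1), leftmargin=15mm, rightmargin=7mm]
\item\label{L1} Each $L_i$ induces a path, whose vertices appear in increasing order.
\item\label{L2} For $i<j$, every vertex of $L_i$ has a neighbor in $L_j$.
\item\label{L3} For $i<j$, if $x\in L_i$ is adjacent to $y\in L_j$, then no vertex of $L_i$ lies strictly between $x$ and $y$ in the order $<$.
\item\label{L4} For every $y\in L_j$, the neighbors of $y$ in $L_1\cup\cdots\cup L_{j-1}$ form a clique.
\end{enumerate}

Picture the layers as horizontal lines, with $L_1$ on top and with $<$ running from left to right. Each vertex $x$ sends edges to all lower layers, and these edges stay in the vertical strip between the two neighbors of $x$ in its own layer. By \ref{L4}, a vertex has at most one neighbor above it if the graph is triangle-free. It has at most two, which are then adjacent, if the graph is $K_4$-free. These are the two patterns that occur in \cite{ST}. A related abstract definition, based on a rooted tree instead of an order, is due to Alecu, Bonnet, Bureo Villafana and Trotignon \cite{ABBT}.

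By \ref{L1} and \ref{L2}, a $k$-layered wheel has a $K_k$ minor, and so it has treewidth at least $k-1$. The graph $K_k$ is itself a $k$-layered wheel, with one vertex in each layer.

\subsection{Earlier results and the main theorem}
The evidence for a positive answer to Question~\ref{q:main} has been \emph{local}: certain small graphs that occur in the layered wheels of \cite{ST} occur in all graphs of large treewidth in the class. Alecu, Chudnovsky, Hajebi and Spirkl \cite{tw11} proved that (even-hole, $K_4$)-free graphs of large treewidth contain all small $K_4$-free chordal graphs. Hajebi \cite{hajebi} extended this work by finding, in even-hole-free graphs of large treewidth and bounded clique number, bounded-size approximations of layered wheels called \emph{phantoms}. Chudnovsky, Codsi, Hajebi and Spirkl \cite{tw19} proved that theta-free graphs of large treewidth with no large basic obstruction contain all small forests.

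The subgraphs found by these results need not have large treewidth. Indeed, no subgraph of bounded size can serve, since the graphs in Theorem~\ref{thm:ST} can be chosen with no short holes. We find the whole layered wheel:

\begin{theorem}\label{thm:main}
For every integer $t\geq 3$, there is an integer $c=c(t)$ such that for all $k\geq 1$, every theta-free graph of treewidth at least $ck$ contains one of the following:
\begin{enumerate}[{\rm(a)}]
\item the complete graph $K_t$;
\item the line graph of a subdivision of $W_{t\times t}$; or
\item a $k$-layered wheel.
\end{enumerate}
\end{theorem}

Thus a hereditary class of theta-free graphs has bounded treewidth if and only if it excludes all three outcomes for some $t$ and $k$. Outcome (b) cannot be dropped, because those graphs have maximum degree at most four. Outcome (c) cannot be dropped, by Theorem~\ref{thm:ST}. The dependence on $k$ is optimal up to the value of $c$. The graphs in (b) contain even holes, so Theorem~\ref{thm:ehf} follows by taking $t=\max\{k,3\}$.

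\subsection{Consequences for sparse obstructions}
Let $\T_t$ be the class of (theta, $K_t$)-free graphs. Let $\C_t$ be the class of graphs in $\T_t$ that contain no line graph of a subdivision of $W_{t\times t}$. Theorem~\ref{thm:main} reduces questions about treewidth in $\C_t$ to questions about layered wheels. Here are two examples.

\begin{corollary}\label{cor:main}
Let $t\geq3$, let $G\in\C_t$ and let $k=\lfloor \tw(G)/c(t)\rfloor\geq1$. Then:
\begin{enumerate}[{\rm(a)}]
\item $G$ has a $(t-1)$-degenerate induced subgraph of treewidth at least $k-1$; and
\item $|V(G)|\geq (1+1/(t-2))^{k-1}$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take a $k$-layered wheel in $G$. By \ref{L4}, each of its vertices has at most $t-2$ neighbors in earlier layers. In any induced subgraph of the wheel, the least vertex of the last layer present therefore has degree at most $t-1$. This gives (a). By \ref{L2}, we also have $(t-2)|L_j|\geq |L_1|+\cdots+|L_{j-1}|$ for all $j$, which gives (b).
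\end{proof}

Hajebi \cite{hajebi} conjectured that large treewidth is always witnessed by an induced subgraph which is complete, complete bipartite or $2$-degenerate. This is false in general \cite{CT}, but by (a) it is true for (theta, triangle)-free graphs. By (b), graphs in $\C_t$ have logarithmic treewidth. The logarithmic bounds for (theta, triangle)-free graphs \cite{tw3} and for (even-hole, $K_t$)-free graphs \cite{tw15} are thus both explained by the exponential growth of the layers.

\section{Channels and other preliminaries}\label{sec:prelim}

Here we split Theorem~\ref{thm:main} into two statements and collect some facts about sparsity. From now on $t\geq3$ is fixed, and \emph{constant} means a number depending only on $t$.

We identify vertex sets with the subgraphs they induce. For $X\subseteq V(G)$, we write $N(X)$ for the set of vertices outside $X$ with a neighbor in $X$, and $N[X]=X\cup N(X)$. Two sets are \emph{anticomplete} if they are disjoint and no edge joins them; otherwise they \emph{touch}. Two disjoint sets are \emph{complete} to each other if all edges between them are present. Paths and trees in a graph are always induced, and $P^*$ is the interior of a path $P$. For $u\notin S$, a \emph{fan from $u$ to $S$} consists of a path from $u$ to each vertex of $S$, where these paths pairwise share only $u$. There may be edges between different paths of a fan.

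A \emph{channel} is a triple $(G,u,v)$, where $u,v$ are distinct non-adjacent vertices of $G$, such that:
\begin{enumerate}[(C1), leftmargin=15mm, rightmargin=7mm]
\item\label{C1} $N(u)$ and $N(v)$ are stable sets; and
\item\label{C2} adding a new vertex adjacent to exactly $u$ and $v$ yields a graph in $\T_t$.
\end{enumerate}
Its \emph{width} is the maximum number of internally disjoint paths from $u$ to $v$. Every induced subgraph of $G$ containing $u$ and $v$ is again a channel. This notion is a variant of the \emph{kaleidoscopes} of \cite{tw11,hajebi}. We will prove:

\begin{theorem}\label{thm:wheel}
There is a constant $c_1$ such that for all $k\geq1$, every channel of width at least $c_1k$ contains a $k$-layered wheel.
\end{theorem}

\begin{theorem}\label{thm:channel}
There is a constant $c_2$ such that for all $k\geq1$, every graph in $\C_t$ of treewidth at least $c_2k$ contains a channel of width at least $k$.
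\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorems~\ref{thm:wheel} and \ref{thm:channel}]
Let $c=c_1c_2$. A theta-free graph for which (a) and (b) fail belongs to $\C_t$. If its treewidth is at least $ck$, then it contains a channel of width at least $c_1k$, and hence a $k$-layered wheel.
\end{proof}

The layers in Theorem~\ref{thm:wheel} are found greedily. We take a shortest path from $u$ to $v$, delete it together with a few vertices near each of its vertices, and repeat. The path may be arbitrarily long, so we cannot afford to lose anything at each of its vertices. Two facts make the procedure work. First, every vertex of the path, away from its ends, has neighbors in all but a bounded number of any internally disjoint paths from $u$ to $v$. Second, two paths that run side by side for long enough must touch, so the damage done by the deletions does not add up along the channel. We prove these facts in Section~\ref{sec:survey}, using tools from Section~\ref{sec:tree}. Theorems~\ref{thm:wheel} and \ref{thm:channel} are proved in Sections~\ref{sec:dredge} and \ref{sec:dig}.

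The class $\T_t$ has bounded expansion by a theorem of Dvo\v{r}\'ak, and so it has bounded weak coloring numbers by a theorem of Zhu. Explicitly:

\begin{theorem}[Dvo\v{r}\'ak \cite{dvorak}; Zhu \cite{zhu}]\label{thm:wcol}
For every $g\geq1$, there is $d=d(g,t)$ such that every graph in $\T_t$ has a vertex ordering with the following property. For each vertex $x$, at most $d$ vertices occur as the least vertex of a path of length at most $g$ starting at $x$.
\end{theorem}

Taking $g=1$, we fix a constant $\delta\geq1$ such that all graphs in $\T_t$ are $\delta$-degenerate. They are then $(\delta+1)$-colorable and have no $K_{\delta+1,\delta+1}$ subgraph.

A \emph{$(g,\gamma)$-guard} for $G$ assigns to each vertex $x$ a set $\Gamma(x)$ of at most $\gamma$ vertices, such that for all distinct non-adjacent $x,y$, every path of length at most $g$ from $x$ to $y$ has an interior vertex in $\Gamma(x)\cup\Gamma(y)$. A guard for $G$ restricts to a guard for each induced subgraph.

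\begin{lemma}\label{lem:guard}
For every $g\geq1$, there is $\gamma=\gamma(g,t)$ such that every $G\in\T_t$ has a $(g,\gamma)$-guard.
\end{lemma}

\begin{proof}
For distinct non-adjacent $x,y$, take a maximal set of internally disjoint paths of length at most $g$ from $x$ to $y$. Let $m$ be their number, and let $I_{xy}$ be the union of their interiors. Then $I_{xy}$ spans at most $\delta gm$ edges. By Tur\'an's theorem, at least $m/(2\delta g+1)$ of the interiors are pairwise anticomplete. As $G$ is theta-free, it follows that $|I_{xy}|\leq 2g(2\delta g+1)$.

Let $R(x)$ be the set of at most $d$ vertices given for $x$ by Theorem~\ref{thm:wcol}. Let $\Gamma(x)$ be the union of $R(x)$ and the sets $I_{xy}$ with $y\in R(x)\setminus N[x]$. Consider a path $P$ of length at most $g$ with non-adjacent ends $x\neq y$. If its least vertex is in $P^*$, then $P^*$ meets $R(x)$. Otherwise we may assume that its least vertex is $y$. Then $y\in R(x)$, and $P^*$ meets $I_{xy}$ by maximality.
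\end{proof}

\section{Three in a tree}\label{sec:tree}

We will find thetas by joining two trees at three leaves. The trees come from the three-in-a-tree theorem, of which we need one direction:

\begin{theorem}[Chudnovsky and Seymour \cite{three}]\label{thm:three}
Let $G$ be a connected graph, and let $Z$ be a set of three vertices not contained in any tree in $G$. Then there are a graph $H$, a partition of $V(G)$ into possibly empty sets $\eta(o)$ indexed by the vertices, edges and triangles $o$ of $H$, and non-empty sets $\eta(e,p)\subseteq\eta(e)$ for each edge $e$ and each end $p$ of $e$, such that the following hold.
\begin{itemize}
\item For distinct edges $e,f$, vertices $x\in\eta(e)$ and $y\in\eta(f)$ are adjacent if and only if $e,f$ have a common end $p$ with $x\in\eta(e,p)$ and $y\in\eta(f,p)$.
\item For a vertex $p$, every vertex of $N(\eta(p))$ lies in $\eta(e,p)$ for some edge $e$ at $p$.
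\item For a triangle $\Delta$, every vertex of $N(\eta(\Delta))$ lies in $\eta(e,p)\cap\eta(e,q)$ for some edge $e=pq$ of $\Delta$.
\item $H$ has exactly three vertices of degree one, and for each $z\in Z$, one of them, say $p$ with incident edge $e$, satisfies $\eta(e,p)=\{z\}$.
\end{itemize}
\end{theorem}

\begin{lemma}\label{lem:cut}
Let $u,r,r'$ be distinct vertices of a connected graph $G$, not contained in a common tree. Then there are disjoint sets $X,Y$, complete to each other, such that each of $X$ and $Y$ meets every path from $u$ to $\{r,r'\}$. Moreover, $u\notin Y$, and every vertex of $Y$ has a neighbor in $Y$.
\end{lemma}

\begin{proof}
Apply Theorem~\ref{thm:three}, and call the sets $\eta(e)$ with $e\in E(H)$ \emph{strips}. Along any path in $G$, list the vertices that lie in strips. The vertices between two consecutive listed ones, if any, lie in a single set $\eta(p)$ or $\eta(\Delta)$. Therefore:

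\sta{\label{st:transition}If two consecutive listed vertices lie in distinct strips $\eta(e),\eta(f)$, then they lie in $\eta(e,p)$ and $\eta(f,p)$ for a common end $p$ of $e$ and $f$.}

In particular, the three vertices of degree one lie in the same component of $H$. Start from the one corresponding to $u$, and walk through vertices of degree two until reaching a vertex $p$ of some other degree, along an edge $e$. Then $p$ has degree at least three, and $r,r'$ do not lie in the strips of the edges traversed. Let $X=\eta(e,p)$, and let $Y$ be the union of the sets $\eta(f,p)$ with $f\neq e$. By \eqref{st:transition}, every path from $u$ to $\{r,r'\}$ meets both $X$ and $Y$. We have $u\notin Y$, and $Y$ is a union of at least two non-empty sets which are complete to each other and to $X$.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $G\in\T_t$, let $A\subseteq V(G)$ be connected, and let $u\in A$ be such that $N(u)$ is stable. Let $r\in N(A)$, and let $S\subseteq N(A)\setminus\{r\}$ with $|S|\geq2\delta+1$. Suppose there is a fan from $u$ to $S$ in $A\cup S$. Then for some $s\in S$, there is a tree in $A\cup\{r,s\}$ containing $u,r,s$.
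\end{lemma}

\begin{proof}
Obtain $G'$ from $G[A\cup S\cup\{r\}]$ by adding a vertex $r'$ and turning $S\cup\{r'\}$ into a clique. A tree in $G'$ containing $u,r,r'$ has exactly one vertex in $S$, and deleting $r'$ from it gives the desired tree. So suppose there is none, and let $X,Y$ be given by Lemma~\ref{lem:cut} for $G'$.

Let $Q$ be a path from $u$ to $r$ in $A\cup\{r\}$. Both $X$ and $Y$ meet $Q$, and $r'$ has no neighbor in $Q$, so $r'\notin X\cup Y$. A vertex of $Y\cap Q$ has a neighbor in $Y$, and the edge between them is an edge of $G$. Since $N_G(u)$ is stable, it follows that $u\notin X$.

Hence each path of the fan contains a vertex of $X$ and a vertex of $Y$, both different from $u$, and at least one of the two is not in $S$. So $|X|,|Y|\geq2\delta+1$, and one of $X,Y$ has at least $\delta+1$ vertices outside $S$. These vertices are complete to the other set in $G$. This gives a $K_{\delta+1,\delta+1}$ subgraph, a contradiction.
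\end{proof}

We need one more consequence of the three-in-a-tree theorem. It is stated in the references for stable sets $S$; the general case follows by passing to a color class.

\begin{theorem}[Chudnovsky and Codsi, Theorem 4.2 in \cite{ti6}; see also Theorem 3.2 in \cite{tw19}]\label{thm:fan}
There is a constant $\phi\geq3$ such that if $G\in\T_t$ has a fan from a vertex to a set $S$ with $|S|\geq\phi$, then some tree in $G$ contains three vertices of $S$.
\end{theorem}

\section{Surveying a channel}\label{sec:survey}

Define the constants
\[
\zeta=12\delta+7,\qquad \sigma=\zeta+1,\qquad \tau=\sigma+6(2\zeta+1).
\]
A channel is \emph{wide} if its width is at least $\zeta$. In this section we show that a wide channel, seen from a distance, looks like a path.

Let $(G,u,v)$ be a channel, and let $x,y$ be distinct non-adjacent vertices. An \emph{$(x,y)$-fork at $u$} is a set $T\subseteq V(G)\setminus\{x,y\}$ containing $u$, such that $T\cup\{x,y\}$ is a tree in which $x$ and $y$ are leaves. Forks at $v$ are defined likewise.

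\begin{lemma}\label{lem:fork}
In a channel, every $(x,y)$-fork at $u$ touches every $(x,y)$-fork at $v$.
\end{lemma}

\begin{proof}
Let $z$ be the new vertex from \ref{C2}. Each fork, together with $x,y,z$, contains a subdivision of $K_{1,3}$ with leaves $x,y,z$. If the forks are anticomplete, then the union of these two subdivisions is a theta.
\end{proof}

The next lemma is the central step of the proof.

\begin{lemma}\label{lem:middle}
Let $(G,u,v)$ be a wide channel. Let $A\ni u$ and $B\ni v$ be connected sets at distance four, and let $w$ be a vertex at distance two from both. Then:
\begin{enumerate}[{\rm(a)}]
\item $w$ has degree at least three; and
\item every path from $u$ to $v$ has a vertex at distance at most four from $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may enlarge $A$ and $B$ so that they are maximal subject to being connected and at distance four. Let $M$ be the set of vertices at distance two from both; then $w\in M$. The sets $N[A]$ and $N[B]$ are anticomplete. By maximality, every vertex of $N(A)$ is at distance three from $B$, and so it has a neighbor in $M$. The same holds for $N(B)$.

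Call distinct $a,a'\in N(A)$ \emph{compatible} if some tree in $A\cup\{a,a'\}$ contains $u,a,a'$. Define compatibility in $N(B)$ in the same way, using $B$ and $v$.

\sta{\label{st:compatible}Let $a,a'\in N(A)$ be compatible, and let $x,y\in M$ be distinct and non-adjacent, each with a neighbor in $\{a,a'\}$. Then $A\cup\{a,a'\}$ includes an $(x,y)$-fork at $u$. The analogous statement holds for $B$ and $v$.}

Note that $x,y$ have no neighbors in $A$. If one of $a,a'$ is adjacent to both $x$ and $y$, take a path from $u$ to that vertex with interior in $A$. Otherwise each of $x,y$ has exactly one neighbor in $\{a,a'\}$, and we take the tree witnessing compatibility. This proves \eqref{st:compatible}.
\medskip

Take $\zeta$ internally disjoint paths from $u$ to $v$. Let $S$ consist of the first vertex of each path in $N(A)$, and let $S'$ consist of the last vertex of each path in $N(B)$. By \ref{C1} and Lemma~\ref{lem:tree}, every vertex of $N(A)$ is compatible with all but at most $2\delta+1$ vertices of $S$. The same is true for $N(B)$ and $S'$.

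For each $x\in M$, fix neighbors $x^A\in N(A)$ and $x^B\in N(B)$. For each $a\in S$ fix a neighbor $x_a\in M$, and for each $b\in S'$ fix a neighbor $y_b\in M$. Let $w'\in M$ be arbitrary, and choose $a\in S$ and $b\in S'$ independently and uniformly at random. Since $\zeta>6(2\delta+1)$, with positive probability
\begin{itemize}
\item $a$ is compatible with each of $w^A$, $(w')^A$ and $(y_b)^A$; and
\item $b$ is compatible with each of $w^B$, $(w')^B$ and $(x_a)^B$.
\end{itemize}
Fix such $a,b$, and write $x=x_a$ and $y=y_b$. Then $x$ and $y$ are equal or adjacent. Otherwise \eqref{st:compatible}, applied to $\{a,y^A\}$ and to $\{b,x^B\}$, gives two anticomplete $(x,y)$-forks, contrary to Lemma~\ref{lem:fork}.

\sta{\label{st:dominate}Both $w$ and $w'$ belong to $N[x]\cup N[y]$.}

By symmetry, suppose that $w$ does not. By \eqref{st:compatible}, there is an $(x,w)$-fork $T\subseteq A\cup\{a,w^A\}$ at $u$, and a $(y,w)$-fork $T'\subseteq B\cup\{b,w^B\}$ at $v$. If $y$ has a neighbor in $\{a,w^A\}$, then \eqref{st:compatible} gives a $(y,w)$-fork at $u$ anticomplete to $T'$, contrary to Lemma~\ref{lem:fork}. So $y$ has no neighbor in $T$, and $y\neq x$. Similarly, $x$ has no neighbor in $T'$. But now $T\cup\{x\}$ is a $(y,w)$-fork at $u$ anticomplete to $T'$, again a contradiction. This proves \eqref{st:dominate}.
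\medskip

By \eqref{st:dominate}, $w$ is adjacent to one of $a,b,x,y$. None of these is $w^A$ or $w^B$, and so (a) holds. Also, $w'$ is at distance at most three from $w$. Since $w'\in M$ was arbitrary, every vertex of $N(A)$ is at distance at most four from $w$. Every path from $u$ to $v$ meets $N(A)$, and so (b) holds.
\end{proof}

Given sets $D_0,\ldots,D_\ell$, we put $D_h=\emptyset$ for all other integers $h$. We write $D_{\leq h}$ and $D_{\geq h}$ for the unions of the sets $D_j$ with $j\leq h$ and with $j\geq h$, respectively.

\begin{theorem}\label{thm:slabs}
Let $(G,u,v)$ be a wide channel with $G$ connected. Let $A\ni u$ and $B\ni v$ be disjoint connected sets, let $P=p_0\cdots p_n$ be a shortest path from $A$ to $B$, and let $\ell=\lfloor n/17\rfloor$. Then $V(G)$ has a partition into connected sets $D_0,\ldots,D_\ell$, called \emph{slabs}, with the following properties.
\begin{enumerate}[{\rm(a)}]
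\item We have $A\subseteq D_0$, $B\subseteq D_\ell$, and $p_i\in D_{\lfloor i/17\rfloor}$ for all $i$. Slabs whose indices differ by at least two are anticomplete.
\item Let $2\leq i\leq n-2$ and $p_i\in D_h$. There is a set $Z_i\subseteq D_{h-\sigma}\cup\cdots\cup D_{h+\sigma}$, with $|Z_i|<\zeta$ and $u,v\notin Z_i$, such that every path from $D_{\leq h-\sigma}\cup\{u\}$ to $D_{\geq h+\sigma}\cup\{v\}$ meets $N[p_i]\cup Z_i$.
\item For every $h$, any two paths that each meet both $D_{h-\tau}$ and $D_{h+\tau}$ touch.
\end{enumerate}
\end{theorem}

\begin{proof}
Since $P$ is shortest, for $2\leq i\leq n-2$ we may apply Lemma~\ref{lem:middle} to the vertex $p_i$ and the sets
\[
A_i=A\cup\{p_0,\ldots,p_{i-2}\},\qquad B_i=B\cup\{p_{i+2},\ldots,p_n\}.
\]

Let $\Lambda_0=A$, let $\Lambda_n=B$, and let $\Lambda_i=\{p_i\}$ for $0<i<n$. Assign each vertex of $G$ to the nearest set $\Lambda_i$, choosing the least index in case of a tie. Let $C_i$ be the set of vertices assigned to $\Lambda_i$; it is connected. A vertex at distance at most four from $p_i$ lies in some $C_j$ with $|i-j|\leq8$. If an edge joined $C_j$ to $C_{j'}$ with $j'\geq j+18$, then $C_0\cup\cdots\cup C_j\cup C_{j'}\cup\cdots\cup C_n$ would contain a path from $u$ to $v$ at distance more than four from $p_{j+9}$. This contradicts Lemma~\ref{lem:middle}(b). So (a) holds if we let $D_h$ be the union of the sets $C_i$ with $\lfloor i/17\rfloor=h$.

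As the channel is wide, (a) implies:

\sta{\label{st:reach}If $|Z|<\zeta$ and $u,v\notin Z$, then for $0\leq j\leq\ell$ there is a path from $u$ to $D_j$ in $D_{\leq j}\setminus Z$, and a path from $v$ to $D_j$ in $D_{\geq j}\setminus Z$.}

Next we prove (b). Delete from $G$ the neighbors of $p_i$ outside $P$. The resulting channel includes $A_i$, $B_i$ and $P$, and in it $p_i$ has degree two. By Lemma~\ref{lem:middle}(a), it is not wide. Menger's theorem gives a set $Z$, with $|Z|<\zeta$ and $u,v\notin Z$, such that $N[p_i]\cup Z$ meets every path from $u$ to $v$ in $G$. Let $Z_i=Z\cap(D_{h-\sigma}\cup\cdots\cup D_{h+\sigma})$.

Suppose some path violates (b), and let $Q$ be a minimal one. Then $Q\subseteq D_{h-\sigma}\cup\cdots\cup D_{h+\sigma}$, and so $Q$ lies in a component $F$ of $G\setminus(N[p_i]\cup Z)$. If $u\notin Q$, then $Q$ meets each of the $\zeta$ slabs $D_{h-\sigma},\ldots,D_{h-2}$. One of them, say $D_j$, is disjoint from $Z$. Since $N[p_i]\subseteq D_{\geq h-1}$, we have $D_j\subseteq F$, and \eqref{st:reach} gives $u\in F$. So $u\in F$ in any case. Similarly $v\in F$, a contradiction. This proves (b).
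\medskip

Finally, suppose that (c) fails for $h$. For $\sigma\leq r\leq\tau$, let $f(r)$ be the maximum number of pairwise anticomplete paths from $D_{h-r}$ to $D_{h+r}$. Then $f$ is non-increasing and $f(\tau)\geq2$.

Let $i=17h$, so that $p_i,p_{i+2}\in D_h$. By (b), a path from $D_{h-\sigma}$ to $D_{h+\sigma}$ that avoids $Z_i\cup Z_{i+2}\cup\{p_i,p_{i+2}\}$ contains neighbors of both $p_i$ and $p_{i+2}$. Three pairwise anticomplete such paths would give a theta. Hence $f(\sigma)\leq2\zeta+2$. By the choice of $\tau$, there is $r$ with $\sigma\leq r\leq\tau-6$ and $f(r)=f(r+6)$.

Let $R_1,R_2$ be two members of a largest family of pairwise anticomplete paths from $D_{h-r-6}$ to $D_{h+r+6}$. For $j\in\{1,2\}$, let $x_j$ be the first vertex of $R_j$ in $D_{h+r+1}$. Let $R_j^-$ and $R_j^+$ be the parts of $R_j$ strictly before and strictly after $x_j$. Then $R_j^-\subseteq D_{\leq h+r}$. Also $R_j^+\subseteq D_{\geq h-r+1}$, since otherwise both $R_j^-$ and $R_j^+$ would contain paths from $D_{h-r}$ to $D_{h+r}$, giving $f(r)>f(r+6)$. It follows that
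\[
U=D_{\leq h-r-3}\cup R_1^-\cup R_2^-\qquad\text{and}\qquad U'=D_{\geq h+r+3}\cup R_1^+\cup R_2^+
\]
are anticomplete connected sets. Each of $x_1,x_2$ has exactly one neighbor in each of them.

\sta{\label{st:forks}$U$ includes an $(x_1,x_2)$-fork at $u$, and $U'$ includes an $(x_1,x_2)$-fork at $v$.}

Suppose the first assertion fails. Apply Lemma~\ref{lem:cut} to $u,x_1,x_2$ in $U\cup\{x_1,x_2\}$, obtaining $X$ and $Y$. By \ref{C1}, we have $u\notin X\cup Y$. If $X\cup Y$ is disjoint from the connected set $D_{\leq h-r-6}$, then $X$ meets $R_1$ and $Y$ meets $R_2$. This is impossible, as $R_1,R_2$ are anticomplete. So $X\cup Y$ meets $D_{\leq h-r-6}$, and since it has diameter at most two, it lies in $D_{\leq h-r-4}$.

Let $Z$ be the smaller of $X$ and $Y$; then $|Z|\leq\delta$. By \eqref{st:reach}, we can go from $u$ to $D_{h-r-3}$ in $U\setminus Z$. We can continue inside $D_{h-r-3}$ to the last vertex of $R_1$ in that slab, and then along $R_1$ to $x_1$. This route avoids $Z$, a contradiction. The same argument, with $v$, $D_{h+r+6}$ and $D_{h+r+3}$ in place of $u$, $D_{h-r-6}$ and $D_{h-r-3}$, applies to $U'$. This proves \eqref{st:forks}.
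\medskip

Now \eqref{st:forks} contradicts Lemma~\ref{lem:fork}. This completes the proof of Theorem~\ref{thm:slabs}.
\end{proof}

\section{Dredging a channel}\label{sec:dredge}

In this section we prove Theorem~\ref{thm:wheel}. Let $\lambda=17(2\tau+6)$, let $\gamma=\gamma(\lambda,t)$ be as in Lemma~\ref{lem:guard}, and let
\[
\mu=17(2\lambda+1)(\gamma+\zeta),\qquad \xi=(2\tau+2)\mu.
\]
The following lemma extracts one layer at a cost of $\xi$ in the width.

\begin{lemma}\label{lem:peel}
Let $(G,u,v)$ be a channel of width $K\geq\xi$, let $\Gamma$ be a $(\lambda,\gamma)$-guard for $G$, and let $P=p_0\cdots p_n$ be a shortest path from $u$ to $v$. Then $G\setminus P^*$ has an induced subgraph $G'$ containing $u,v$, such that $(G',u,v)$ has width at least $K-\xi$, and every path $Q$ from $u$ to $v$ in $G'$ satisfies the following.
\begin{enumerate}[{\rm(a)}]
\item For all $i$, no neighbor of $p_i$ in $Q^*$ belongs to $\Gamma(p_i)$.
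\item For $2\leq i\leq n-2$, the vertex $p_i$ has a neighbor in $Q$.
\item Say that a vertex is \emph{near $p_i$} if it is at distance at most two in $G'$ from $N(p_i)\cap V(G')$. If $b\geq a+2$, $q\in Q$ is near $p_a$, and $q'\in Q$ is near $p_b$, then $q$ comes strictly before $q'$ on $Q$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $G$ is connected. Apply Theorem~\ref{thm:slabs} to $\{u\}$, $\{v\}$ and $P$, obtaining slabs $D_0,\ldots,D_\ell$ and sets $Z_i$. Put $Z_i=\emptyset$ for $i\in\{0,1,n-1,n\}$. For $0\leq i\leq n$, let $\Gamma_i$ be the set of vertices of $\Gamma(p_i)$ at distance at most $\lambda$ from $p_i$, and let
\[
X_i=(\{p_i\}\cup Z_i\cup\Gamma_i)\setminus\{u,v\}.
\]
Let $X=X_0\cup\cdots\cup X_n$ and $G'=G\setminus X$. Then (a) is immediate, and (b) follows from Theorem~\ref{thm:slabs}(b).

We have $|X_i|\leq\gamma+\zeta$, and $X_i$ meets only slabs whose index is within $\lambda$ of $\lfloor i/17\rfloor$. Hence each slab contains at most $\mu$ vertices of $X$.

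\sta{\label{st:width}The channel $(G',u,v)$ has width at least $K-\xi$.}

Let $S\subseteq V(G')\setminus\{u,v\}$ with $|S|<K-\xi$. We must show that $u,v$ lie in one component of $G'\setminus S$. For each $j$, the set $W_j=D_j\cup\cdots\cup D_{j+2\tau+1}$ contains at most $\xi$ vertices of $X$. So some path from $u$ to $v$ in $G$ avoids $S\cup(X\cap W_j)$. If $\ell\leq2\tau+1$, we are done by taking $j=0$. Otherwise, for $0\leq j\leq\ell-2\tau-1$, this path has a subpath $R_j\subseteq W_j\setminus(S\cup X)$ meeting both $D_j$ and $D_{j+2\tau+1}$. We may choose the first of these subpaths to contain $u$ and the last to contain $v$. Both $R_j$ and $R_{j+1}$ meet $D_{j+1}$ and $D_{j+2\tau+1}$, so they touch by Theorem~\ref{thm:slabs}(c). The union of the paths $R_j$ is therefore connected. This proves \eqref{st:width}.
\medskip

It remains to prove (c). Let $i=a+1$, let $A=\{p_0,\ldots,p_{i-1}\}$ and let $B=\{p_{i+1},\ldots,p_n\}$. Delete from $G$ the vertex $p_i$ and the sets $X_j\setminus P$ with $|j-i|\leq\lambda$, and let $G''$ be the component containing $u$. At most $\mu$ vertices were deleted and $K\geq\mu+\zeta$, so $(G'',u,v)$ is a wide channel. It includes $A$, $B$ and the component of $G'$ containing $Q$.

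The distance from $A$ to $B$ in $G''$ exceeds $\lambda$. Otherwise a shortest path between them has length at most $\lambda$ and interior disjoint from $P$. Its ends $p_j,p_{j'}$ satisfy $j<i<j'\leq j+\lambda$, because $P$ is shortest in $G$. As $\Gamma$ is a guard, this path has an interior vertex in $\Gamma_j\cup\Gamma_{j'}$, and that vertex was deleted.

Apply Theorem~\ref{thm:slabs} to $G''$, $A$ and $B$, obtaining slabs $E_0,\ldots,E_m$ with $m\geq2\tau+6$. In $G''$, the vertex $q$ is at distance at most three from $A$, and $q'$ is at distance at most three from $B$. So $q\in E_{\leq3}$ and $q'\in E_{\geq2\tau+3}$. In particular, $q,q'$ are distinct and non-adjacent. If $q'$ comes before $q$ on $Q$, then the subpaths of $Q$ from $u$ to $q'$ and from $q$ to $v$ are anticomplete, and both meet $E_3$ and $E_{2\tau+3}$. This contradicts Theorem~\ref{thm:slabs}(c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wheel}]
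Let $c_1=2\xi$, and let $(G_0,u,v)$ be a channel of width at least $c_1k\geq(k+1)\xi$. Fix a $(\lambda,\gamma)$-guard $\Gamma$ for $G_0$. We define induced subgraphs $G_0\supseteq\cdots\supseteq G_k$, where $G_i$ has width at least $(k+1-i)\xi$, and a shortest path $P_i$ from $u$ to $v$ in each $G_i$. Namely, $G_{i+1}$ is given by Lemma~\ref{lem:peel} applied to $G_i$, $P_i$ and the restriction of $\Gamma$. Thus for all $i<j$, the conclusions of Lemma~\ref{lem:peel} hold with $P=P_i$ and $Q=P_j$.

Let $j\geq1$. The first four vertices of $P_j$ are near $u$, and the last four are near $v$. By Lemma~\ref{lem:peel}(c), $P_j$ has at least eight vertices. Let $L_j$ be obtained from $P_j$ by removing its first two and last two vertices. The paths $L_1,\ldots,L_k$ are disjoint, and we show that they are the layers of a layered wheel.

Let $1\leq i<j$ and $x\in L_i$. By Lemma~\ref{lem:peel}(b), $x$ has a neighbor in $P_j$. By Lemma~\ref{lem:peel}(c), no such neighbor is among the first four or the last four vertices of $P_j$. So \ref{L2} holds, and moreover:

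\sta{\label{st:interior}For $i<j$, every neighbor in $L_j$ of a vertex of $L_i$ belongs to $L_j^*$.}

Suppose $y\in L_j$ has two non-adjacent neighbors $x,x'$ in earlier layers. Then $y\in\Gamma(x)\cup\Gamma(x')$, contrary to Lemma~\ref{lem:peel}(a). So \ref{L4} holds.

We construct the order by inserting the layers one at a time, starting with $L_k$. Each layer is directed from $u$ to $v$. Suppose that $U=L_{i+1}\cup\cdots\cup L_k$ has been ordered so that \ref{L1} and \ref{L3} hold within $U$, where $1\leq i<k$. Write $L_i=x_1\cdots x_m$.

\sta{\label{st:order}If $b\geq a+2$, and $y,y'\in U$ are neighbors of $x_a$ and $x_b$ respectively, then $y<y'$.}

Let $y\in L_j$ and $y'\in L_{j'}$. If $j=j'$, this follows from Lemma~\ref{lem:peel}(c). Suppose $j<j'$. By \eqref{st:interior}, $y$ has a successor in $L_j$, and by \ref{L2} this successor has a neighbor $q\in L_{j'}$. By \ref{L3} we have $y<q$. As $q$ is near $x_a$, Lemma~\ref{lem:peel}(c) gives $q<y'$. If $j>j'$, let $q'\in L_j$ be a neighbor of the predecessor of $y'$ in $L_{j'}$. The same reasoning gives $y<q'<y'$. This proves \eqref{st:order}.
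\medskip

Insert $x_1$ before all of $U$. For $b\geq2$, insert $x_b$ directly after the greatest vertex of $U$ that has a neighbor in $\{x_1,\ldots,x_{b-1}\}$. Vertices inserted at the same place are ordered by their indices. Then \ref{L1} holds for $L_i$. Let $y\in U$ be a neighbor of $x_a$. If $a<m$, then $y<x_{a+1}$ by construction. If $a>1$, then $x_{a-1}<y$, by \eqref{st:order} or by the placement of $x_1$. So \ref{L3} holds as well. This completes the proof of Theorem~\ref{thm:wheel}.
\end{proof}

\section{Digging a channel}\label{sec:dig}

It remains to prove Theorem~\ref{thm:channel}. We first show that it is enough to find two non-adjacent vertices joined by many paths. The digraph in the next proof, and the bound on its stable sets, come from \cite{tw19}.

\begin{lemma}\label{lem:pair}
There is a constant $c_3$ such that for all $k\geq1$, if $G\in\T_t$ has non-adjacent vertices $x,y$ joined by $c_3k$ internally disjoint paths, then $G$ contains a channel of width at least $k$.
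\end{lemma}

\begin{proof}
Let $c_3=32\phi^2(\delta+1)^3$. For each of the paths $P$, let $x_P$ be the neighbor of $x$ in $P$. Choose $n=c_3k/(\delta+1)$ of the paths so that the vertices $x_P$ form a stable set. Define a digraph on these paths, with an arc from $P$ to $Q\neq P$ when $x_P$ has a neighbor in $Q^*$.

Suppose some $\phi$ of the paths span no arc. Deleting $x$ from them leaves a fan from $y$, in whose union each $x_P$ has degree one. By Theorem~\ref{thm:fan}, this union contains a subdivision of $K_{1,3}$ whose leaves are three of the vertices $x_P$. Adding $x$ gives a theta, a contradiction.

By Tur\'an's theorem, the average in-degree $d$ is therefore at least $n/(4\phi)\geq2$. By convexity, some two paths $P,P'$ have at least $n\binom d2/\binom n2\geq n/(32\phi^2)=(\delta+1)^2k$ common out-neighbors. Let $u=x_P$ and $v=x_{P'}$. For each common out-neighbor $Q$, take a path from $u$ to $v$ with interior in $Q^*\setminus\{x_Q\}$. Choose $k$ of these paths so that the neighbors of $u$ in them form a stable set, and so do the neighbors of $v$. In their union, $x$ is adjacent to exactly $u$ and $v$. So their union is a channel of width at least $k$.
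\end{proof}

It is known that graphs in $\C_t$ of large treewidth have such a pair $x,y$, with a polynomial bound; see Section~2 of \cite{tw19}. The rest of this section gives a linear bound.

A \emph{haven of order $w$} in $G$ assigns to each $Z\subseteq V(G)$ with $|Z|<w$ a component $\beta(Z)$ of $G\setminus Z$, so that any two of these components touch. We use the following two results.

\begin{theorem}[Seymour and Thomas \cite{haven}]\label{thm:haven}
A graph has a haven of order $w$ if and only if its treewidth is at least $w-1$.
\end{theorem}

\begin{theorem}[Korhonen \cite{korhonen}, with Lemma 3.6 in \cite{aboulker}]\label{thm:korhonen}
For all $m,t$, if $G$ has an induced minor of maximum degree at most $m$ and of sufficiently large treewidth, then $G$ contains a subdivision of $W_{t\times t}$ or the line graph of such a subdivision.
\end{theorem}

Let $\beta$ be a haven of order $w$. A \emph{barrier} for $X\subseteq V(G)$ is a set $Z$ with $|Z|<w$ and $\beta(Z)\cap X=\emptyset$. The \emph{rank} $\rho(X)$ is the minimum size of a barrier for $X$, or $w$ if there is none. A set $S$ with $|S|<w$ is \emph{tight} if $S=N(\beta(S))$ and no set $Z$ with $|Z|\leq|S|$ has $\beta(Z)\subsetneq\beta(S)$. We record the standard properties of these notions, with their reasons.

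\begin{enumerate}[(H1), leftmargin=12mm]
\item\label{H1} If $\beta(Z)\cap Z'=\emptyset$, then $\beta(Z)\subseteq\beta(Z')$, since the two components touch. Consequently $\beta(N(\beta(Z)))=\beta(Z)$, and $\rho(X\cup X')\leq\rho(X)+\rho(X')$.

\item\label{H2} If $\rho(X),\rho(X')\geq m$, then there are $m$ disjoint paths from $X$ to $X'$. Indeed, $\beta(Z)$ meets both sets whenever $|Z|<m$, so Menger's theorem applies. We always choose these paths to meet $X$ only in their first vertex and $X'$ only in their last.

\item\label{H3} Let $Z,Z'$ be barriers for $X,X'$ with $|Z|+|Z'|<w$, and put $B=\beta(Z)$ and $B'=\beta(Z')$. The sets $N(B\cap B')$ and $N(B\cup B')$ lie in $Z\cup Z'$ and intersect only within $Z\cap Z'$. So their sizes sum to at most $|Z|+|Z'|$. As $\beta(Z\cup Z')\subseteq B\cap B'$, they are barriers for $X\cup X'$ and $X\cap X'$ respectively. In particular, $\rho$ is submodular on sets of rank less than $w/2$.

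\item\label{H4} If $\rho(X)<w$, then $X$ has a tight barrier of size $\rho(X)$: take a smallest barrier $S$ with $\beta(S)$ minimal. Every tight set $S$ has $\rho(S)=|S|$. Indeed, a smaller barrier $Z$ for $S$ would have $\beta(Z)=\beta(S)$ by \ref{H1} and tightness, and hence $S\subseteq Z$.

\item\label{H5} For $|S|<w$, the map $Z\mapsto\beta(S\cup Z)$ is a haven of order $w-|S|$ in the graph $\beta(S)$. We denote its rank function by $\rho_S$. By \ref{H1}, we have $\rho_S(X\cap\beta(S))\leq\rho(X)$ for all $X$.
\end{enumerate}

\begin{lemma}\label{lem:rich}
For every $m\geq1$, there is $w_0(m)\geq m$ such that for every haven of order at least $w_0(m)$ in a graph $G\in\C_t$, some vertex $x$ has $\rho(N[x])\geq m$.
\end{lemma}

\begin{proof}
Suppose a haven of order $w\geq m$ has no such vertex. Then $V(G)$ can be partitioned into connected sets $C$ such that each $N[C]$ has a barrier $Z_C$ of size less than $m$. Choose such a partition with as few parts as possible.

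Let $C,C'$ be distinct parts that touch, and suppose $C'\cap Z_C=\emptyset$. Since $C'$ meets $N[C]$, it lies in a component of $G\setminus Z_C$ other than $\beta(Z_C)$. Then $Z_C$ is a barrier for $N[C\cup C']$, and the two parts could be merged. So every other part touching $C$ meets $Z_C$. Hence the graph $G'$ obtained by contracting each part has maximum degree less than $m$.

Given fewer than $\lfloor w/m\rfloor$ parts, let $Z$ be the union of their sets $Z_C$. Then $\beta(Z)$ is disjoint from these parts, and so it determines a component of the graph obtained from $G'$ by deleting them. This defines a haven of order $\lfloor w/m\rfloor$ in $G'$. Subdivisions of $W_{t\times t}$ contain thetas, so Theorems~\ref{thm:haven} and \ref{thm:korhonen} bound $w$ in terms of $m$ and $t$.
\end{proof}

\begin{lemma}\label{lem:private}
Let $G\in\C_t$ have a haven of order $w$, and let $Y\subseteq V(G)$ with $w\geq2\rho(Y)+w_0(m)$. Let $Y_1,\ldots,Y_m$ be disjoint subsets of $Y$ with $\rho(Y\setminus Y_i)<\rho(Y)$ for all $i$. Then there are vertices $y_i\in Y_i$, and a fan from some vertex to $\{y_1,\ldots,y_m\}$ that contains no other vertex of $Y$.
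\end{lemma}

\begin{proof}
Let $S$ be a tight barrier for $Y$ of size $\rho(Y)$, and let $B=\beta(S)$. By \ref{H2} and \ref{H4}, there are $|S|$ disjoint paths from $Y$ to $S$. They avoid $B$.

Fix $i$, let $Z$ be a smallest barrier for $Y\setminus Y_i$, and let $B'=\beta(Z)$. By \ref{H3}, $N(B\cap B')$ is a barrier for $Y$, and hence $|N(B\cup B')|\leq|Z|<|S|$. A path from $Y\setminus Y_i$ to $S$ starts outside $B\cup B'$ and ends in $N[B\cup B']$, so it meets $N(B\cup B')$. Therefore one of our paths starts at a vertex $y_i\in Y_i$. Let $s_i$ be its last vertex.

Let $S'=\{s_1,\ldots,s_m\}$. By \ref{H5} and Lemma~\ref{lem:rich}, some $v\in B$ has $\rho_S(N[v]\cap B)\geq m$. It suffices to find a fan from $v$ to $S'$ in $B\cup S'$. If there is none, then some $Z\subseteq(B\cup S')\setminus\{v\}$ with $|Z|<m$ meets all paths from $v$ to $S'$ in $B\cup S'$. The set $\beta(S\cup Z)$ meets $N[v]$, and so it contains $v$. Hence $N(\beta(S\cup Z))\subseteq Z\cup(S\setminus S')$. By \ref{H1}, this gives a barrier for $Y$ smaller than $S$, a contradiction.
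\end{proof}

We now improve Lemma~\ref{lem:rich} to a linear bound. The way tight sets are advanced in \eqref{st:grow} below is adapted from a standard method for finding forest minors; see for instance \cite{BRST,LS}.

\begin{theorem}\label{thm:rich}
There is a constant $c_4$ such that for all $k\geq1$ and every haven of order at least $c_4k$ in a graph $G\in\C_t$, some vertex $x$ has $\rho(N[x])>k$.
\end{theorem}

\begin{proof}
By Ramsey's theorem, choose $m_0$ such that every $2$-coloring of the triples of an $m_0$-set has a monochromatic $\phi$-subset. Let $m=(\delta+1)m_0$ and $\kappa=(\delta+1)\phi k$. Choose the constant $c_4$ so that
\[
c_4k\geq 10m^3\kappa+w_0(\phi)+w_0(m)\qquad\text{for all }k\geq1.
\]
All barriers below have size at most $3m^3\kappa$, so the hypotheses on the order of the haven will always be met. Suppose that $\rho(N[x])\leq k$ for every vertex $x$.

\sta{\label{st:ball}For every vertex $x$, we have $\rho(N[N[x]])\leq\kappa$.}

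Suppose not. Since $N(x)$ is $(\delta+1)$-colorable, by \ref{H1} there is a stable set $I\subseteq N(x)$ such that $Y=N[I\cup\{x\}]$ has rank more than $\phi k$. Choose $I$ minimal. Then $|I|\geq\phi$ and $\rho(Y)\leq(\phi+1)k$. For $q\in I$, let $Y_q=Y\setminus N[(I\setminus\{q\})\cup\{x\}]$. These sets are disjoint, and $\rho(Y\setminus Y_q)<\rho(Y)$ by minimality. Apply Lemma~\ref{lem:private} to $\phi$ of them, and then apply Theorem~\ref{thm:fan} to the union of the resulting fan. We obtain a tree, anticomplete to $x$, in which three vertices of $I$ have exactly one neighbor each. Together with these three vertices and $x$, it contains a theta. This proves \eqref{st:ball}.

\sta{\label{st:grow}There are a tight set $S$ with $|S|\leq2m^3\kappa$, a vertex $u\notin N[\beta(S)]$, and disjoint sets $T_1,\ldots,T_m\subseteq V(G)\setminus(\beta(S)\cup\{u\})$, such that for each $i$: {\rm(i)} every vertex of $T_i\cap S$ is joined to $u$ by a path with interior in $T_i\setminus S$; and {\rm(ii)} $|T_i\cap S|\geq m^2\kappa$.}

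By Lemma~\ref{lem:rich}, choose $u$ with $\rho(N[u])\geq m$. Start with a tight barrier $S$ for $N[u]$ of size $\rho(N[u])\leq k$, and with disjoint paths $T_1,\ldots,T_m$ from $N[u]$ to $S$ given by \ref{H2}. All requirements except (ii) hold, and $|T_i\cap S|=1$ for all $i$. We describe a step which increases $|S|$ and a chosen $|T_i\cap S|$ by the same amount, between $1$ and $k$. It leaves $|T_j\cap S|$ unchanged for $j\neq i$, and it preserves the other requirements. Repeating this step until (ii) holds gives $|S|\leq k+m(m^2\kappa+k)\leq2m^3\kappa$.

Let $B=\beta(S)$ and choose $s\in T_i\cap S$. Let $S'$ be a tight barrier for $S\cup N[s]$ of minimum size. Then $\beta(S')\subsetneq B$, because $s$ has a neighbor in $B$. Hence $|S|<|S'|\leq|S|+k$. Also $S'$ lies in the graph $J=N[B]\setminus\{s\}$. Put $X=(S\setminus\{s\})\cup(N(s)\cap B)$.

By \ref{H2}, there are $|S'|$ disjoint paths from $S\cup N[s]$ to $S'$. They lie in $J$ and start in $X$. There are also $|S|$ disjoint paths from $S$ to $S'$, and those starting in $S\setminus\{s\}$ lie in $J$. The subsets of $X$ that can be linked into $S'$ in $J$ are the independent sets of a matroid \cite{perfect}. So there are $|S'|$ disjoint paths in $J$ from $X$ to $S'$ whose first vertices include all of $S\setminus\{s\}$. Apart from their first vertices, these paths lie in $B$. They meet $S'$ only in their last vertices, and so they avoid $\beta(S')$.

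Add each path starting in $T_j\cap S$ to $T_j$, and add each path starting in $N(s)\cap B$ to $T_i$. Replacing $S$ by $S'$ completes the step. This proves \eqref{st:grow}.
\medskip

Fix $S$, $u$ and $T_1,\ldots,T_m$ as in \eqref{st:grow}, and let $B=\beta(S)$. For $s\in S$, let $Y(s)$ be the set of vertices of $B$ at distance at most two from $s$ in the graph $B\cup\{s\}$. For $R\subseteq S$, let $Y(R)=\bigcup_{s\in R}Y(s)$. Then
\[
|R|\leq\rho_S(Y(R))\leq\kappa|R|.
\]
The upper bound follows from \eqref{st:ball} and \ref{H5}. For the lower bound, suppose that $Z\subseteq B$ with $|Z|<|R|$, and that $\beta(S\cup Z)$ avoids $Y(R)$. Then $N(\beta(S\cup Z))\subseteq Z\cup(S\setminus R)$ is a barrier for $S$ smaller than $S$, contrary to \ref{H4}.

\sta{\label{st:generic}There are vertices $s_i\in T_i\cap S$ such that the set $R=\{s_1,\ldots,s_m\}$ satisfies $\rho_S(Y(R\setminus\{s_i\}))<\rho_S(Y(R))$ for all $i$.}

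Let $R_0\subseteq S$ have size $m-1$, and let $R_1$ be the set of all $s\in S$ with $\rho_S(Y(R_0\cup\{s\}))=\rho_S(Y(R_0))$. By submodularity, $|R_1|\leq\rho_S(Y(R_1))=\rho_S(Y(R_0))<m\kappa$. Now choose the vertices $s_i\in T_i\cap S$ independently and uniformly at random. By (ii), each of the $m$ required inequalities fails with probability less than $1/m$. This proves \eqref{st:generic}.
\medskip

By (i), there is a fan from $u$ to $R$ whose union $F$ meets $N[B]$ only in $R$. Apply Lemma~\ref{lem:private} in the graph $B$, with $Y=Y(R)$ and $Y_i=Y(R)\setminus Y(R\setminus\{s_i\})$. We obtain vertices $y_i\in Y_i$ and a fan to them, whose union $F'\subseteq B$ contains no other vertex of $Y(R)$.

Each $y_i$ has a neighbor in $B\setminus Y(R)$, so it is not adjacent to $s_i$. Hence $F$ and $F'$ are anticomplete, and $s_i,y_i$ have a common neighbor $x_i\in B$. For $j\neq i$, the vertex $x_i$ is adjacent to neither $s_j$ nor $y_j$, because $y_i\notin Y(s_j)$ and $y_j\notin Y(s_i)$. So the vertices $x_i$ are distinct and lie outside $F\cup F'$, and the only neighbors of $x_i$ in $F\cup F'$ are $s_i$ and $y_i$.

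Choose $m_0$ indices for which the vertices $x_i$ form a stable set. Consider any three of these indices. If the three vertices $s_i$ lay in a tree in $F$ and the three vertices $y_i$ lay in a tree in $F'$, then $G$ would contain a theta. By the choice of $m_0$, there are therefore $\phi$ indices such that either no three of their vertices $s_i$ lie in a tree in $F$, or no three of their vertices $y_i$ lie in a tree in $F'$. Both cases contradict Theorem~\ref{thm:fan}. This completes the proof of Theorem~\ref{thm:rich}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:channel}]
Let $c_2=c_3c_4+t$, and let $G\in\C_t$ have treewidth at least $c_2k$. By Theorem~\ref{thm:haven}, $G$ has a haven of order $c_3c_4k+t$. For every set $S$ of fewer than $t$ vertices, \ref{H5} and Theorem~\ref{thm:rich} give a vertex $x\notin S$ with $\rho(N[x])>c_3k$. So there are at least $t$ such vertices, and two of them, say $x$ and $y$, are non-adjacent. By \ref{H2}, there are $c_3k$ disjoint paths from $N[x]$ to $N[y]$. They avoid $x$ and $y$, and so they extend to internally disjoint paths from $x$ to $y$. By Lemma~\ref{lem:pair}, $G$ contains a channel of width at least $k$. This completes the proof of Theorem~\ref{thm:channel}, and hence of Theorem~\ref{thm:main}.
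\end{proof}

\begin{thebibliography}{99}

\bibitem{aboulker} P.~Aboulker, I.~Adler, E.~J.~Kim, N.~L.~D.~Sintiari and N.~Trotignon. On the tree-width of even-hole-free graphs. \emph{European J. Combin.}, 98:103394, 2021.

\bibitem{tw3} T.~Abrishami, M.~Chudnovsky, S.~Hajebi and S.~Spirkl. Induced subgraphs and tree decompositions III. Three-path-configurations and logarithmic treewidth. arXiv:2109.01310.

\bibitem{ABBT} B.~Alecu, \'E.~Bonnet, P.~Bureo Villafana and N.~Trotignon. Every graph is essential to large treewidth. arXiv:2502.14775.

\bibitem{tw11} B.~Alecu, M.~Chudnovsky, S.~Hajebi and S.~Spirkl. Induced subgraphs and tree decompositions XI. Local structure in even-hole-free graphs of large treewidth. arXiv:2309.04390.

\bibitem{BRST} D.~Bienstock, N.~Robertson, P.~Seymour and R.~Thomas. Quickly excluding a forest. \emph{J. Combin. Theory Ser. B}, 52:274--283, 1991.

\bibitem{ti6} M.~Chudnovsky and J.~Codsi. Tree-independence number VI. Thetas and pyramids. arXiv:2509.15458.

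\bibitem{tw19} M.~Chudnovsky, J.~Codsi, S.~Hajebi and S.~Spirkl. Induced subgraphs and tree decompositions XIX. Thetas and forests. arXiv:2506.05602.

\bibitem{simple} M.~Chudnovsky, D.~Fischer, S.~Hajebi, S.~Spirkl and B.~Walczak. A simple layered-wheel-like construction. arXiv:2507.06169.

\bibitem{tw15} M.~Chudnovsky, P.~Gartland, S.~Hajebi, D.~Lokshtanov and S.~Spirkl. Induced subgraphs and tree decompositions XV. Even-hole-free graphs with bounded clique number have logarithmic treewidth. arXiv:2402.14211.

\bibitem{three} M.~Chudnovsky and P.~Seymour. The three-in-a-tree problem. \emph{Combinatorica}, 30:387--417, 2010.

\bibitem{CT} M.~Chudnovsky and N.~Trotignon. On treewidth and maximum cliques. \emph{Innovations in Graph Theory}, 2:223--243, 2025.

\bibitem{dvorak} Z.~Dvo\v{r}\'ak. Induced subdivisions and bounded expansion. \emph{European J. Combin.}, 69:143--148, 2018.

\bibitem{hajebi} S.~Hajebi. Chordal graphs, even-hole-free graphs and sparse obstructions to bounded treewidth. arXiv:2401.01299.

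\bibitem{korhonen} T.~Korhonen. Grid induced minor theorem for graphs of small degree. \emph{J. Combin. Theory Ser. B}, 160:206--214, 2023.

\bibitem{LS} A.~Leaf and P.~Seymour. Tree-width and planar minors. \emph{J. Combin. Theory Ser. B}, 111:38--53, 2015.

\bibitem{perfect} H.~Perfect. Applications of Menger's graph theorem. \emph{J. Math. Anal. Appl.}, 22:96--111, 1968.

\bibitem{GMV} N.~Robertson and P.~Seymour. Graph minors. V. Excluding a planar graph. \emph{J. Combin. Theory Ser. B}, 41:92--114, 1986.

\bibitem{haven} P.~Seymour and R.~Thomas. Graph searching and a min-max theorem for tree-width. \emph{J. Combin. Theory Ser. B}, 58:22--33, 1993.

\bibitem{ST} N.~L.~D.~Sintiari and N.~Trotignon. (Theta, triangle)-free and (even hole, $K_4$)-free graphs. Part 1: Layered wheels. \emph{J. Graph Theory}, 97:475--509, 2021.

\bibitem{zhu} X.~Zhu. Colouring graphs with bounded generalized colouring number. \emph{Discrete Math.}, 309:5562--5568, 2009.

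\end{thebibliography}

\end{document}
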